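\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\C{{\mathbf C}}
\newcommand\Z{{\mathbf Z}}
\newcommand\E{{\mathbf E}}
\newcommand\eps{\varepsilon}
\newcommand\SL{\operatorname{SL}}
\newcommand\supp{\operatorname{supp}}
\newcommand\cF{\mathcal F}
\newcommand\cD{\mathcal D}
\newcommand\cK{\mathcal K}
\newcommand\cC{\mathcal C}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Quantitative mixing for progressions]{Quantitative mixing for progressions of every length in quasirandom groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that progressions $(x,xg,\dots,xg^{k-1})$ of any fixed length mix in every finite $D$-quasirandom group, with error $O_k(\exp(-c_k\sqrt{\log D}))$. The error is a negative power of $D$ when the group is quasisimple, or when its simple quotients are alternating or of bounded rank. In particular it is $O_k(|F|^{-c_k(d-1)})$ in $\SL_d(F)$, uniformly in $d$ and $F$. The proof uses a martingale along a normal series, degree lowering for Gowers norms, the commutation of left and right translations, and character bounds for simple groups.
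\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$, an integer $k\ge2$ and functions $f_0,\dots,f_{k-1}\colon G\to\C$, put
$$\Lambda^*_{k,G}(f_0,\dots,f_{k-1}):=\E_{g\in G}\Big|\E_{x\in G}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\E f_i\Big|,$$
where $\E$ is the uniform average. For indicator functions, this measures how far the number of progressions with a typical shift $g$ is from its value for random sets.

Representations of small dimension prevent $\Lambda^*_{k,G}$ from being small. Gowers \cite{gowers} called $G$ \emph{$D$-quasirandom} if its non-trivial irreducible representations all have dimension at least $D$. This gives the bound $D^{-1/2}$ when $k=2$, and he asked about longer progressions.

For $k=3$ and $G=\SL_d(F)$, Tao \cite{tao} proved the bound $O_d(|F|^{-\min(d-1,2)/8})$, and conjectured a power saving for every $k$. Peluse \cite{peluse} counted three-term progressions in the remaining non-abelian simple groups. Bhangale, Harsha and Roy \cite{bhr} did so in all $D$-quasirandom groups, with error $O(D^{-1/8})$. For $k\ge4$ the only published mixing result we know is also in \cite{tao}. It gives an error $o(1)$ for $k=4$ in $\SL_2(F)$, with $g$ restricted to be diagonalisable.

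Our first theorem covers all lengths and all quasirandom groups. Throughout, $c_k>0$ depends only on $k$.

\begin{theorem}\label{first}
If $G$ is a finite $D$-quasirandom group, then
$$\Lambda^*_{k,G}(f_0,\dots,f_{k-1})\ll_k\exp(-c_k\sqrt{\log D})\prod_i\|f_i\|_\infty.$$
\end{theorem}

This comes from a power saving in a parameter that depends only on the simple quotients of $G$. A simple group of Lie type is a central quotient of a group $\mathbf G^\sigma$, with $\mathbf G$ simply connected. Let $r$ be the rank of $\mathbf G$, and let $q$ be the absolute value of the eigenvalues of $\sigma$ on the character lattice; for untwisted groups $q$ is the size of the field. For a non-abelian simple group $S$ define
$$Q(S):=\begin{cases}m&\text{if }S=A_m,\\ \max(q,\exp\sqrt{r\log q})&\text{if $S$ is of Lie type},\\ 1&\text{otherwise},\end{cases}$$
making any choice in the finitely many ambiguous cases. For a non-trivial perfect group $G$, let $Q(G)$ be the least value of $Q(S)$ on its simple quotients.

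\begin{theorem}\label{second}
If $G$ is a non-trivial finite perfect group, then
$$\Lambda^*_{k,G}(f_0,\dots,f_{k-1})\ll_kQ(G)^{-c_k}\prod_i\|f_i\|_\infty.$$
\end{theorem}

The group $A_m$ has a non-trivial representation of dimension $m-1$, and a simple group of Lie type has one of dimension $q^{O(r)}$. Hence Theorem \ref{second} implies Theorem \ref{first}. It also saves a power of $D$ whenever the simple quotients are alternating or of bounded rank, whatever the other composition factors are. For quasisimple groups we need no bound on the rank.

\begin{theorem}\label{third}
If $G$ is a finite quasisimple $D$-quasirandom group, then
$$\Lambda^*_{k,G}(f_0,\dots,f_{k-1})\ll_kD^{-c_k}\prod_i\|f_i\|_\infty.$$
\end{theorem}

By \cite{land}, this gives the error $O_k(|F|^{-c_k(d-1)})$ in $\SL_d(F)$.

\begin{remark}
One would like the bound $D^{-c_k}$ in every $D$-quasirandom group, and we do not prove this. The loss occurs in extensions of classical groups of large rank, where we average over the cyclic group $\langle g\rangle$, and this group is too often small. We do not compute $c_k$, and our proofs use the classification of finite simple groups. For counting three-term progressions, the bound of \cite{bhr} is better than Theorem \ref{first}.
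\end{remark}

Sections \ref{general-sec} and \ref{exp-sec} contain preliminary estimates. In Section \ref{red-sec} we reduce Theorem \ref{second} to one step of a normal series, with a loss independent of the length of the series. Sections \ref{meta-sec} and \ref{nil-sec} treat nilpotent steps. They are modelled on the Borel subgroup argument of \cite{tao}, with the degree lowering method of Peluse and Prendiville \cite{pp} in place of Szemer\'edi's theorem. Section \ref{dir-sec} compares Gowers norms along conjugate subgroups. The last three sections treat the other steps and prove Theorem \ref{third}.

\subsection{Asymptotic notation}
If Theorem \ref{second} fails for some $k$, there is a sequence of examples with $1$-bounded $f_i$, with $Q=Q(G)\to\infty$, and with $\Lambda^*_{k,G}\ge Q^{-o(1)}$. The same holds for Theorem \ref{third}, with $Q$ the least dimension of a non-trivial representation. We therefore let all objects depend on an index tending to infinity along a non-principal ultrafilter, with a parameter $Q\to\infty$. An object is \emph{fixed} if it is independent of the index. The length $k$ and the orders of all Gowers norms are fixed.

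A quantity is \emph{negligible} if its modulus is at most $Q^{-c}$ for some fixed $c>0$, and \emph{large} otherwise. It is \emph{moderate} if its modulus is at most $Q^{o(1)}$. A set is large if its density is large, and a function is moderate if its supremum norm is moderate.

Suppose a family is specified at each index. If a quantity is negligible (or large, or moderate) for every choice of a member, then it is so uniformly, since we may choose the worst member. We use this without comment.

We write $P_Hf(x):=\E_{h\in H}f(xh)$ and $L_cf(x):=f(cx)$, and $\cC$ for complex conjugation.

\section{A general bound for $\Lambda^*_{k,G}$}\label{general-sec}

We recall some standard facts on box norms; see \cite[Appendix B]{gt}. Let a finite abelian group $A$ act on a finite set, with the action written additively. For subgroups $A_1,\dots,A_d$ put
$$\Delta_hf(x):=\prod_{\omega\in\{0,1\}^d}\cC^{|\omega|}f(x+\omega\cdot h),\qquad \|f\|_{A_1,\dots,A_d}^{2^d}:=\E_x\E_{h\in A_1\times\dots\times A_d}\Delta_hf(x).$$
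When all $A_j$ equal $A$ this is the norm $U^d(A)$. The norm does not decrease if a subgroup is shrunk or a further subgroup is appended. Nor does it decrease if each $h_j$ is replaced by the difference of two independent, identically distributed elements of $A_j$.

The \emph{box inequality} states that
\begin{equation}\label{box}
|\E\,f\,b_1\cdots b_d|\le\|f\|_{A_1,\dots,A_d}
\end{equation}
if each $b_j$ is $1$-bounded and $A_j$-invariant. We use the same name for the version on a product of $d$ probability spaces, in which $b_j$ omits the $j$th variable. If $\phi_j\colon P\to A$ are homomorphisms of finite abelian groups and the $b_j$ are any $1$-bounded functions, then
\begin{equation}\label{cs}
\Big|\E_x\E_{p\in P}f(x)\prod_{j=1}^db_j(x+\phi_j(p))\Big|\le\|f\|_{\phi_1(P),\dots,\phi_d(P)}.
\end{equation}
This is \eqref{box} for the subgroups $\{(-\phi_j(p),p)\}$ of $A\times P$.

Let $\cD^d(A)$ be the convex hull of the functions $\E_{h\in A^d}\prod_{\omega\ne0}b_\omega(x+\omega\cdot h)$ with $1$-bounded $b_\omega$. It is closed under products: in a product of two such functions, put $h'=h+h_0$ and average over $h_0$ last. We have $|\langle f,u\rangle|\le\|f\|_{U^d(A)}$ for $u\in\cD^d(A)$. Conversely, if $f$ is $1$-bounded then $\|f\|_{U^d(A)}^{2^d}=\langle f,u\rangle$ for some $u\in\cD^d(A)$ whose $b_\omega$ all equal $f$ or $\bar f$.

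Now let $T$ be a random abelian subgroup of a finite group $\Gamma$, with conjugation-invariant law. Define
$$N_s(f)^{2^s}:=\E_T\|f\|_{U^s(T)}^{2^s}=\E_T\E_{h\in T^s}\E_x\prod_\omega\cC^{|\omega|}f(xh^\omega),$$
where $h^\omega=\prod h_j^{\omega_j}$. Subgroups act on the right unless we say otherwise; the left action gives the same $N_s$. Let $\cF^s$ be the convex hull of the functions $\E_T\E_{h\in T^s}\prod_{\omega\ne0}b_\omega(xh^\omega)$, where the $1$-bounded $b_\omega$ do not depend on $T$. This set is invariant under left and right translation, and $|\langle f,F\rangle|\le N_s(f)$ for $F\in\cF^s$. In particular, if $F\in\cF^s$ has large $L^2$ norm, then $N_s(F)$ is large.

A multilinear average, viewed as a function of one input, is a pairing with the \emph{dual function} of that input. If an average of $1$-bounded functions is large, then each dual function has large $L^2$ norm. The average stays large when the input is replaced by anything that correlates with its dual function. For the average over cubes defining $N_s$, every dual function lies in $\cF^s$.

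We also need a standard use of the Hahn--Banach theorem \cite{hb}.

\begin{lemma}\label{hahn}
Let $F$ be $1$-bounded, and let $\cD$ be a closed balanced convex set of $1$-bounded functions. Suppose that every $1$-bounded function having large inner product with $F$ has large inner product with a member of $\cD$. Then for each large $\eps$ there is a moderate $M$ such that $F$ is within $\eps$ of $M\cD$ in $L^1$.
\end{lemma}

\begin{proof}
Otherwise the conclusion fails for $M=Q^c$ with some fixed $c>0$. Separation gives a $1$-bounded $e$ with $|\langle e,F\rangle|\ge\eps+Q^c\sup_{u\in\cD}|\langle e,u\rangle|$, contrary to the hypothesis.
\end{proof}

For $1$-bounded $f_0,\dots,f_{k-1}$ on $G$, write
$$\lambda(g):=\Big|\E_x\prod_if_i(xg^i)\Big|^2.$$

\begin{proposition}\label{gen}
The following hold for each $i$.
\begin{itemize}
\item[(i)] If $T\le G$ is abelian with boundedly many generators, then $\E_{t\in T}\lambda(t)\ll\|f_i\|_{U^k(T)}^2$.
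\item[(ii)] If $H\le G$ and $\E_{g\in H}\lambda(g)$ is large, then $\E_{g\in H}\|f_i\|_{U^k(\langle g\rangle)}$ is large.
\end{itemize}
\end{proposition}

\begin{proof}
Expand $\lambda$ as an average over $G\times G$ of the functions $f_j\otimes\bar f_j$. By \eqref{cs}, the left side of (i) is at most $\|f_i\otimes\bar f_i\|_{U^{k-1}(k!T)}$. Since $k!T$ has bounded index, the $2^{k-1}$th power of this is
$$\ll\E_{h\in T^{k-1}}|\E\Delta_hf_i|^2\le\|f_i\|_{U^k(T)}^{2^k}.$$

For (ii) we use the $W$-trick of Green and Tao. Write $\Z/|H|\Z=C_1\oplus C_2$, where $C_1$ accounts for the primes up to $w$. The map $g\mapsto g^u$ permutes $H$ when $u$ is a unit. So, with $\nu$ the normalised indicator of the units of $C_2$,
$$\E_g\lambda(g)=\E_g\E_{u_1\in C_1^\times}\E_{u\in C_2}\nu(u)\lambda(g^{u_1+u}).$$
The forms $u+\omega\cdot h$ are pairwise independent modulo each prime $p$. Hence every product of a subset of the $\nu(u+\omega\cdot h)$ has mean $\prod_{p>w}(1+O(p^{-2}))$, and $\|\nu-1\|_{U^k(C_2)}^{2^k}\ll1/w$. By \eqref{box}, applied to the subgroups $\{(-jv,v):v\in C_2\}$ for $0\le j<k$, replacing $\nu$ by $1$ costs $O(w^{-1/2^k})$. As $|C_1|\le w|C_1^\times|$, we obtain
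$$\E_g\lambda(g)\le w\,\E_g\E_{t\in\langle g\rangle}\lambda(t)+O(w^{-1/2^k}).$$
Choose $w$ moderate and sufficiently big, and apply (i).
\end{proof}

\section{Expansion}\label{exp-sec}

We first record the character bounds that we use. Let $K$ be quasisimple, and let $\theta$ be a non-trivial irreducible character of $K$. If $K$ is of Lie type and $x$ is not central, then by \cite{gluck}, \cite{lt} and \cite{land},
\begin{equation}\label{ratio}
\frac{|\theta(x)|}{\theta(1)}\le q^{-c},\qquad\text{and for classical $K$,}\quad\frac{|\theta(x)|}{\theta(1)}\le q^{-c\supp(x)}.
\end{equation}
Here $c>0$ is absolute, and $\supp(x)$ is the least codimension of an eigenspace of $x$ on the natural module over the algebraic closure. The minimal polynomial of $x$ has degree at most $\supp(x)+1$. So in all Lie types the ratio is at most a fixed negative power of the order of $x$ modulo the centre.

Now let $K/Z(K)=A_m$ with $m\to\infty$. Call $g$ \emph{typical} if it has at most $\log^2m$ cycles, one of which has even length. This fails with probability $O(m^{-1/2})$. We have
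\begin{equation}\label{alt}
|\theta(g^u)|/\theta(1)\le m^{-1/2+o(1)}\qquad\text{for typical $g$ and }1\le u\le m^{o(1)}.
\end{equation}
Indeed, $g^u$ has $m^{o(1)}$ cycles, so $|\chi(g^u)|\le\chi(1)^{1/2+o(1)}$ for all irreducible characters $\chi$ of $S_m$ by \cite{ls}. Since $g^u$ commutes with an odd permutation, its character ratios in $A_m$ are among those in $S_m$. Faithful characters of the double cover have degree at least $2^{m/2-2}$, and for them we use $|\theta(g^u)|^2\le|C_K(g^u)|\le\exp(m^{o(1)})$.

For the rest of this section, $G$ is perfect with $Q(G)\ge Q$, and $g$ is a uniformly random element of $G$.

\begin{lemma}\label{order}
Let $R$ be moderate. In any non-trivial quotient of $G$, the probability that $g$ has order at most $R$ is negligible.
\end{lemma}

\begin{proof}
We may pass to a simple quotient. In $A_m$, the cycle through a given point has length at most $R$ with probability $O(R/m)$.

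In $\mathbf G^\sigma$, the semisimple part of $g$ is distributed, up to conjugacy, as a uniform element $t$ of the finite maximal torus $T_w$, with $w$ uniform in the Weyl group; see \cite[Chapter 12]{dm}. For a root $\alpha$, the element $\alpha(t)$ has order at most $R$ with probability at most $R^2/|\alpha(T_w)|$. Since $|T_w|\ge(q-1)^r$, some simple root has $|\alpha(T_w)|\gg q$. This suffices unless $q$ is moderate.

In that case $\sqrt{r\log q}\ge\log Q$, so $d:=\sqrt{r/\log q}\to\infty$ and the group is classical. The permutation of coordinates that determines $T_w$ is uniform in $S_r$ or $S_{r+1}$. It has at least $r/d$ cycles with probability at most $(r+2)2^{-r/d}$, which is negligible. Otherwise it has a cycle of length at least $d$. The ratio of two consecutive coordinates on this cycle gives a root with $|\alpha(T_w)|\gg q^{d-2}\ge Q^{1-o(1)}$.
\end{proof}

Let $K$ be minimal among the non-central normal subgroups of $G$, and put $Z:=K\cap Z(G)$. Such subgroups play a similar role in \cite{ns}. The second centre of a perfect group equals its centre. Hence $K=[K,G]$, and $K/Z$ is a chief factor on which $G$ acts non-trivially. There are three cases.
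\begin{itemize}
\item[(A)] $V:=K/Z$ is an elementary abelian $p$-group.
\item[(B)] $K$ is a central product of two or more quasisimple factors, permuted transitively by $G$.
\item[(C)] $K$ is quasisimple. Its outer automorphism group is then solvable, so $G=KC_G(K)$ and $K/Z$ is a quotient of $G$.
\end{itemize}

For an irreducible representation $\theta$ of $K$ and an automorphism $h$ of $K$, define $\tau_\theta(h)$ as follows. It is zero if $h$ does not fix $\theta$. Otherwise it is the modulus of the normalised trace of a unitary operator implementing $h$ on the space of $\theta$. Decomposing into $K$-isotypic components shows that any representation $\pi$ of a group in which $K$ is normal satisfies
\begin{equation}\label{cliff}
|\operatorname{tr}\pi(h)|/\dim\pi\le\E_\theta\,\tau_\theta(h).
\end{equation}
Here $\theta$ is weighted by the dimension of its isotypic component. If $K$ is a central product of quasisimple factors, then $\theta=\bigotimes\theta_j$, and a cycle of $h$ of length $n$ on the factors contributes at most $\theta_j(1)^{1-n}$. Thus
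\begin{equation}\label{moved}
\tau_\theta(h)\le2^{-l/2},
\end{equation}
where $l$ is the number of factors that are moved by $h$ and have $\theta_j\ne1$.

\begin{proposition}\label{pair}
Let $M\ge1$ be moderate. Then $\E_g|\chi(g^M)|/\chi(1)$ is negligible for every non-trivial irreducible character $\chi$ of $G$. Consequently:
\begin{itemize}
\item[(i)] in a non-trivial transitive action, $g^M$ fixes a given point with negligible probability;
\item[(ii)] if $v,w$ are unit vectors in a unitary representation $\pi$ without invariant vectors, then $\E_g|\langle\pi(g^M)v,w\rangle|$ is negligible.
\end{itemize}
\end{proposition}

\begin{proof}
Put $h=g^M$. If $\chi$ is induced from a maximal subgroup, then $|\chi(h)|/\chi(1)$ is at most the proportion of cosets fixed by $h$. So it suffices to bound the left side of \eqref{cliff} when $\pi$ is either a primitive irreducible representation or the permutation representation of a primitive action. We may assume that $\pi$ is faithful. In the linear case, abelian normal subgroups are scalar. In the permutation case, $Z=1$ and $K$ is transitive.

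In case (A), the normalised trace is at most $|[V,h]|^{-1/2}$. In the permutation case this holds because the fixed points, if any, form an orbit of $C_V(h)$. In the linear case, the operators $\theta(v)$, for coset representatives $v$ of $Z$ in $K$, form a basis of the endomorphisms of $\theta$. Conjugation by $h$ permutes them up to scalars, so $\tau_\theta(h)^2\le|C_V(h)|/|V|$. The order of $h$ on $V$ is at most $|[V,h]|^2$, so Lemma \ref{order} applies.

In case (B), let $h$ move $n$ factors. Its order on the factors is at most $2^n$, so it suffices to bound the normalised trace by $e^{-cn}$. In the linear case this is \eqref{moved}. In the permutation case, let $K_I$ be the product of a set $I$ of factors. Its orbits have a common size $N_I$, and $\theta$ is trivial on $K_I$ with probability $1/N_I$. Thus $\E_\theta2^{-l/2}=\E_I1/N_I$, where $I$ contains each moved factor independently with probability $1-2^{-1/2}$.

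It remains to see that $N_I\ge2^{|I|/2}$. The group $K_I$ is faithful on each orbit, since the kernel is normal in the transitive group $K$. Take $J\subset I$ minimal with $K_J$ transitive on an orbit. Adding the factors of $J$ one at a time at least doubles the orbit size at each step, so $N_I\ge2^{|J|}$. Also $K_{I\setminus J}$ centralises $K_J$ and so acts freely, giving $N_I\ge2^{|I\setminus J|}$.

In case (C), write $g=xc$ with $x\in K$ and $c\in C_G(K)$ uniform. Then $\tau_\theta(h)=|\theta(x^M)|/\theta(1)$. The trivial $\theta$ has negligible weight. For the others, use \eqref{alt}, or \eqref{ratio} and Lemma \ref{order}.

Taking $M=1$ and using $\E|\chi|^2=1$, we see that $1/\chi(1)$ is negligible. Now (i) follows by decomposing the permutation character. For (ii), apply $\E_g(\pi\otimes\bar\pi)(g^M)$ to $v\otimes\bar v$. This operator has negligible norm off the invariant vectors, and the invariant part of $v\otimes\bar v$ is negligible by Schur orthogonality.
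\end{proof}

\section{A reduction to one normal subgroup}\label{red-sec}

We will deduce Theorem \ref{second} from the following statement.

\begin{theorem}\label{fourth}
Let $G$ be perfect with $Q(G)\ge Q$, and let $K$ be a minimal non-central normal subgroup. If the $f_i$ are $1$-bounded and $P_Kf_i=0$ for some $i$, then $\E_g\lambda(g)$ is negligible.
\end{theorem}

Assume this for now. We first strengthen it to an $L^2$ bound in two of the functions. Suppose that $i\ne i'$, that $P_Kf_i=0$, that $\|f_i\|_2,\|f_{i'}\|_2\le1$, and that the other functions are $1$-bounded. Split $f_i$ and $f_{i'}$ at height $R$, and apply $1-P_K$ to both pieces of $f_i$. The low pieces contribute $O(R^2\eta)$ to $\E_g|\E_x\prod_jf_j(xg^j)|$, with $\eta$ negligible. The high pieces have $L^1$ norm $O(1/R)$. By Proposition \ref{pair}(ii),
$$\E_{x,g}|u(xg^i)||u'(xg^{i'})|\le\|u\|_1\|u'\|_1+\eta\|u\|_2\|u'\|_2,$$
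so the remaining terms contribute $O(1/R+\eta)$. With $R=\eta^{-1/3}$ the total is $O(\eta^{1/3})$.

Working upwards from the trivial group, choose normal subgroups $G=K_0>\dots>K_n=1$ such that $K_{j-1}/K_j$ is a minimal non-central normal subgroup of $G/K_j$. Put $d_j:=P_{K_j}-P_{K_{j-1}}$. Then
$$\prod_if_i(xg^i)-\prod_i\E f_i=\sum_{j=1}^n\sum_{I\ne\emptyset}\prod_{i\in I}d_jf_i(xg^i)\prod_{i\notin I}P_{K_{j-1}}f_i(xg^i).$$
Terms with $|I|=1$ have mean zero in $x$. To every other term we apply the strengthened bound in $G/K_j$, with the same $\eta$ for all $j$. Since the $d_j$ are mutually orthogonal projections,
$$\Lambda^*_{k,G}\ll\eta^{1/3}\sum_{i\ne i'}\sum_j\|d_jf_i\|_2\|d_jf_{i'}\|_2\ll\eta^{1/3}.$$
This proves Theorem \ref{second}.

In case (C), Theorem \ref{fourth} follows from Theorem \ref{third}. Indeed, write $x$ and $g$ as products of elements of $K$ and $C_G(K)$, and hold the latter constant. In cases (A) and (B), Proposition \ref{gen}(ii) reduces it to the following claim, where $N_k$ is defined by $T=\langle g\rangle$:
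\begin{equation}\label{goal}
N_k(f)\text{ is negligible if $f$ is $1$-bounded and }P_Kf=0.
\end{equation}
It remains to prove \eqref{goal} and Theorem \ref{third}.

\section{Gowers norms in a metabelian group}\label{meta-sec}

Let $N_s$ be any of the norms from Section \ref{general-sec}, and let $B$ be an abelian normal subgroup of $\Gamma$, acting on the left. A \emph{fibre character} for $B$ is a $1$-bounded function with $\chi(bx)=\xi_x(b)\chi(x)$ for $b\in B$, where the \emph{frequency} $\xi_x\in\hat B$ depends only on $Bx$. The next lemma is a form of the degree lowering argument of \cite{pp}.

\begin{lemma}\label{lower}
Let $B_1,B_2,\dots$ be subgroups of $B$. Suppose that for each fibre character $\chi$ with $N_s(\chi)$ large, there are a moderate $M$ and a large set of $x$ such that $\chi(x)\ne0$ and $\xi_x$ is trivial on $B_M$. If $F\in\cF^s$, $d\ge2$ and $\|F\|_{U^d(B)}$ is large, then $\|F\|_{U^{d-1}(B_M)}$ is large for some moderate $M$.
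\end{lemma}

\begin{proof}
For some large $\delta$, the function $\Delta_hF$ has a Fourier coefficient of modulus at least $\delta$ on $Bx$ for a large set of pairs $(h,Bx)$, with $h\in B^{d-2}$. On such cosets let $\chi_h$ be the corresponding character, with phase chosen to make the correlation positive. Let $\chi_h=0$ elsewhere. Then $\E_h\langle\Delta_hF,\chi_h\rangle$ is large.

Write $F=\E_yF_y$, where $y$ comprises all the parameters in the definition of $\cF^s$. Expand only the factor $F(x+h_1+\dots+h_{d-2})$ of $\Delta_hF$. Each other factor omits some $h_j$. Apply the box inequality in $h$ for each $x,y$. It follows that, for a large set of pairs $h^{(0)},h^{(1)}$, the fibre character $\prod_\omega\cC^{|\omega|}\chi_{h^{(\omega)}}$ correlates with a member of $\cF^s$. Here $h^{(\omega)}$ takes its $j$th coordinate from $h^{(\omega_j)}$.

Apply the hypothesis and pigeonhole $M$ and $h^{(1)}$. For a large set of $(h,Bx)$, the function $\chi_h$ is non-zero on $Bx$, and its frequency agrees on $B_M$ with a product $\zeta_{x,h}$ of characters, each independent of some $h_j$. Define $\zeta_{x,h}$ by the same formula for all $(h,Bx)$. By positivity,
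$$\E_{x,h}\big|\E_{v\in B_M}\Delta_hF(x+v)\overline{\zeta_{x,h}(v)}\big|^2=\E_{x,h}\E_{v\in B_M}\Delta_h\Delta_vF(x)\,\zeta_{x,h}(v)$$
is large. Another application of the box inequality in $h$ shows that $\|F\|_{B_M,B,\dots,B}$, with $d-2$ copies of $B$, is large. The claim follows by monotonicity.
\end{proof}

\begin{proposition}\label{meta}
Let $\Gamma=B\rtimes C$, with $B$ abelian and $C=\langle g\rangle$ finite cyclic. Define $N_s$ by a uniformly random conjugate of $C$. There is a fixed $n$, depending only on $s$, with the following property. If $f$ is $1$-bounded and $N_s(f)$ is large, then $\|P_{(g^M-1)^nB}f\|_2$ is large for some moderate $M\ge1$.
\end{proposition}

\begin{proof}
Write $B$ and $C$ additively, and elements of $\Gamma$ as pairs $(v,j)$. The cosets of conjugates of $C$ are the sets $\{(a+g^jb,j):j\in C\}$. Call a subgroup \emph{admissible} if it is the image of $B$ under a product of boundedly many operators $g^M-1$, with each $M\ge1$ moderate. All such bounds below depend only on $s$.

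\emph{Step 1: if $F$ is $1$-bounded and $N_s(F)$ is large, then $\|F\|_{U^{2^s-1}(B')}$ is large for some admissible $B'$.} By monotonicity, we may take each $h_l$ to be the difference of two random integers in $[1,R]$. If $R$ is moderate and sufficiently big, we can select $h$ such that the integers $\omega\cdot h$ ($\omega\ne0$) are non-zero and
$$\E_{j,a,b}\prod_\omega\cC^{|\omega|}F(a+g^{j+\omega\cdot h}b,\,j+\omega\cdot h)$$
is large. By \eqref{cs}, $F$ has large box norm along the subgroups $(g^{\omega\cdot h}-1)B$. These contain a common admissible subgroup.

\emph{Step 2: every admissible $B'$ satisfies the hypothesis of Lemma \ref{lower}, with $B_M=(g^M-1)^{4^s}B'$.} Let $\chi$ be a fibre character for $B'$ with $N_s(\chi)$ large. Given $a,b$, let $\xi(j)$ be its frequency at $(a+g^jb,j)$, written additively. Average $a$ and $b$ over cosets of $B'$. For a large set of $(a,b)$, we find a large set of cubes $(j,h)$ in the support of $\chi$ with
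\begin{equation}\label{two}
\sum_\omega(-1)^{|\omega|}\xi(j+\omega\cdot h)=0,\qquad\sum_\omega(-1)^{|\omega|}g^{\omega\cdot h}\xi(j+\omega\cdot h)=0.
\end{equation}
Here $g$ acts on frequencies by precomposition. Both equations are invariant under the symmetries of the cube. After discarding at most half of the cubes, every vertex of a remaining cube is the base point of a large set of solutions of \eqref{two}.

Solve the first equation for $\xi(j)$. Then expand each of the other terms by the second equation, using a new parameter $h_\omega\in C^s$. For a large set of $(j,p)$, where $p=(h,(h_\omega)_{\omega\ne0})$, this gives
\begin{equation}\label{nested}
\xi(j)=\sum_\alpha\pm g^{\psi_\alpha(p)}\xi(j+\phi_\alpha(p)).
\end{equation}
Here $\alpha=(\omega,\omega')$ runs over pairs of non-zero vertices, $\psi_\alpha=\omega'\cdot h_\omega$, and $\phi_\alpha=\omega\cdot h+\omega'\cdot h_\omega$. Choose $p_\alpha$ with $\phi_\alpha(p_\alpha)=0$ and $\psi_\alpha(p_\alpha)=1$.

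By repeated Cauchy--Schwarz, \eqref{nested} holds at all the points $p+\sum_\alpha m_\alpha^{(\epsilon_\alpha)}p_\alpha$, $\epsilon_\alpha\in\{0,1\}$, for a large set of $j$, $p$ and integers $m^{(0)}_\alpha,m^{(1)}_\alpha\in[1,R]$. The lower bound on the density does not depend on $R$. So for a suitable moderate $R$ we may assume $m_\alpha^{(0)}\ne m_\alpha^{(1)}$ for all $\alpha$. Sum these identities with coefficients $\prod_\alpha(-1)^{\epsilon_\alpha}g^{-m_\alpha^{(\epsilon_\alpha)}}$. The term indexed by $\alpha$ cancels in the sum over $\epsilon_\alpha$, leaving
$$\prod_\alpha\big(g^{-m_\alpha^{(0)}}-g^{-m_\alpha^{(1)}}\big)\xi(j)=0.$$
Pigeonholing $M=\prod_\alpha|m^{(0)}_\alpha-m^{(1)}_\alpha|$ completes Step 2.

\emph{Step 3.} By Step 1 and repeated use of Lemma \ref{lower}, every $F\in\cF^s$ of large $L^2$ norm correlates with $P_{B'}F$ for some admissible $B'$. Apply this in turn to the dual functions at the vertices $\omega\ne0$ in the average defining $N_s(f)$. Each of these inputs is replaced by a function invariant under an admissible subgroup. The subgroups obtained all contain some $(g^M-1)^nB$. The last input $f$ can then be averaged over that subgroup without changing the result.
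\end{proof}

Conjugating $g$ by a random element of $B$, and applying the proposition on each coset of $B\langle g\rangle$, gives the following.

\begin{corollary}\label{metacor}
Let $H\le G$, let $B$ be an abelian normal subgroup of $H$, and let $f$ be $1$-bounded on $G$. If $\E_{g\in H}\|f\|_{U^k(\langle g\rangle)}$ is large, then $\E_{g\in H}\|P_{(g^M-1)^nB}f\|_2^2$ is large for some fixed $n$ and moderate $M\ge1$.
\end{corollary}

\section{The case of nilpotent $K$}\label{nil-sec}

We now prove \eqref{goal} in case (A). We begin with a statement in the spirit of the Hall--Higman theorem.

\begin{lemma}\label{hh}
Let $\xi$ be a vector in a finite $\mathbf F_p[G]$-module, $n$ fixed and $M\ge1$ moderate. If $(g^M-1)^n\xi=0$ for all $g$ in a large set $U$, then $\xi$ is fixed by $G$.
\end{lemma}

\begin{proof}
If $p$ is moderate, then $g^{Mp^n}\xi=\xi$ on $U$, and Proposition \ref{pair}(i) applies. So assume that $p$ exceeds every moderate quantity, and that $\xi$ generates the module.

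We use the following principle. Let $U',Y\subset G$ be large and $d$ moderate. Suppose that for all $y\in G$ and $u\in U'$, we have $yu^{Mj}\in Y$ either for all $0\le j<p$ or for at most $d$ such $j$. Then $Y=G$.

To prove it, let $\beta$ be the density of $Y$, and let $J$ be moderate. For random $y\in G$ and $u\in U'$, the average $\E_{1\le j\le J}1_Y(yu^{Mj})$ takes values in $[0,d/J]\cup\{1\}$. It has mean $\beta$, and by Proposition \ref{pair}(ii) its variance is at most $1/J$ plus a negligible quantity. So $\beta(1-\beta)\le(d+2)/J$ for every moderate $J$, and $\gamma:=1-\beta$ is negligible. If $y\notin Y$, then $yu^{Mj}\notin Y$ for some $1\le j\le d+1$. Proposition \ref{pair}(ii) now gives $\gamma\le(d+1)(\gamma+\eta)\gamma$ with $\eta$ negligible. Hence $\gamma=0$.

For $t$ in a large set $U'$, the set $Y_t=\{y:(t^M-1)^ny\xi=0\}$ is large, since it contains every $y$ with $y^{-1}ty\in U$. For $u\in U$, the vector $u^{Mj}\xi$ is a polynomial in $j$ of degree less than $n$. The principle gives $Y_t=G$. Thus $(t^M-1)^n$ annihilates the module for $t\in U'$.

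For such $t$ and any $y$, the operator $z(j)=yt^{Mj}$ is a polynomial in $j$. The principle applies to $Y=\{y:(y^M-1)^n=0\}$, which contains $U'$. So $(z(j)^M-1)^n=0$ for all $j$, and hence identically, as the degree is moderate. If $y$ is unipotent, then $1+z+\dots+z^{M-1}$ is invertible over $\mathbf F_p[[j]]$, and so $(z-1)^n=0$. Therefore the subgroup generated by the $t^M$, $t\in U'$, acts by unipotent operators. By Proposition \ref{pair}(i) this subgroup is $G$. So $G$ acts as a $p$-group, and since it is perfect it acts trivially.
\end{proof}

Let $K'=[K,K]$, which is central in $G$. The group $K/K'$ is elementary abelian, since it is generated by commutators $[x,g]$, and $[x,g]^p\equiv[x^p,g]=1$. It has no non-trivial $G$-invariant character. Corollary \ref{metacor}, Plancherel's theorem and Lemma \ref{hh}, applied in $G/K'$, show that
\begin{equation}\label{abel}
N_k(u-P_Ku)\text{ is negligible for every moderate $K'$-invariant }u.
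\end{equation}
We may therefore assume $K'\ne1$. For each non-trivial character $\psi$ of $K'$, the form $\psi([\cdot,\cdot])$ on $V$ is non-zero and $G$-invariant, hence non-degenerate. So the irreducible representations of $K$ that are non-trivial on $K'$ have dimension $|V|^{1/2}$, which is not moderate.

\subsection{Control by a Gowers norm on $K'$}
We claim that if $F$ is $1$-bounded and $N_k(F)$ is large, then $\|F\|_{U^d(K')}$ is large for some fixed $d$. Select $h$ as in Step 1 of Proposition \ref{meta}, and replace $(x,g)$ by $(xab^{-1},bgb^{-1})$ with $a,b\in K$. For a large set of $(x,g)$, we obtain a large average
$$\E_{a,b\in K}\prod_jF_j(a\,t_jb^{-1}t_j^{-1}).$$
Here the $F_j$ are $1$-bounded, $F_0=F(x\,\cdot)$, $t_0=1$, and the other $t_j$ are powers of $g$ with non-zero moderate exponents. By Lemma \ref{order} we may assume that $1/|[V,t_j]|$ is negligible for $j\ne0$.

Regard the factors as functions on $\Xi=(K\times K)/\{(z,z):z\in Z\}$, and embed $Z$ by the first coordinate. The $j$th function is right-invariant under the abelian subgroup $A_j=\{(t_jct_j^{-1},c):c\in K\}$. Each of its right translates is invariant under a conjugate of $A_j$, and all these conjugates lie in the abelian group $A_jZ$. So one application of \eqref{box} removes any bounded product of translates of $F_j$. It replaces every other factor by a bounded product of its right translates and their conjugates.

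Do this for each $j\ne0$ in turn. We are left with a large average of a product of functions $F_0(\kappa\delta_\alpha)$ or their conjugates, where $\kappa\in\Xi$ and $\delta_0=1$. In $\Xi/A_0Z\cong V$, each other $\delta_\alpha$ is a non-empty sum of independent uniform elements of the groups $[V,t_j]$. So it is non-zero outside an event of negligible probability. By non-degeneracy, the homomorphism $c\mapsto[c,\delta_\alpha]$ from $A_0$ to $K'$ is then onto. Replacing $\kappa$ by $\kappa c$ turns $F_0(\kappa\delta_\alpha)$ into $F_0(\kappa\delta_\alpha[c,\delta_\alpha])$. The claim follows from \eqref{cs}.

\subsection{The non-trivial frequencies}
Next we claim that $N_k(\chi)$ is negligible if $\chi$ is a fibre character for $K'$ whose frequency is non-trivial throughout its support. Suppose not. For a large $\eps$, let $X$ be the set of $x$ whose frequency occurs on less than a proportion $\eps$ of $xK$. Put $u_z(x)=1_X(x)\xi_x(z)$ for $z\in K'$. Averaging over translation by $K'$ gives
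$$N_k(1_X\chi)^{2^k}\le\E_zN_k(u_z)^{2^k}.$$
Each $u_z$ is $K'$-invariant, and $\E_z\|P_Ku_z\|_2^2\le\eps$. So the right side is $O(\sqrt\eps)$ by \eqref{abel}. For suitable $\eps$ we may thus discard $X$. Splitting the rest into at most $1/\eps$ pieces, we may assume that the frequency is constant on each coset of $K$.

Now $\chi\overline{L_c\chi}$ is $K'$-invariant for $c\in K$. By Cauchy--Schwarz,
$$\E_{c\in K}N_k(\chi\overline{L_c\chi})^{2^k}\ge N_k(\chi)^{2^{k+1}}.$$
But Schur orthogonality gives $\E_c\|P_K(\chi\overline{L_c\chi})\|_2^2\le|V|^{-1/2}$. This contradicts \eqref{abel} and proves the claim.

The two claims and Lemma \ref{lower}, with all $B_M=K'$, show that every $F\in\cF^k$ of large $L^2$ norm correlates with $P_{K'}F$. As in Step 3 of Proposition \ref{meta}, if $N_k(f)$ is large then so is $N_k(P_{K'}f)$. Together with \eqref{abel}, this proves \eqref{goal} in case (A).

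\section{Comparing conjugate directions}\label{dir-sec}

Let $T$ be an abelian subgroup of a finite group $\Gamma$ such that
\begin{equation}\label{gap}
\dim\rho^T\le\eta\dim\rho\quad\text{for all non-trivial irreducible }\rho,
\end{equation}
with $\eta$ negligible. Define $N_s$ by a uniformly random conjugate of $T$, and consider the following property.

\begin{itemize}
\item[$(H_s)$] There is a fixed $n$ such that, if $f$ is moderate and $N_s(f)$ is large, then $\|f\|_{U^n(T')}$ is large for every conjugate $T'$ of $T$, acting on either side.
\end{itemize}

By \eqref{gap}, the operator $\mathcal A=\E_{T'}P_{T'}$ has norm at most $\eta$ on functions of mean zero. So $(H_1)$ holds.

A \emph{flag} is a pair $(x,T')$, with $x\in\Gamma$ and $T'$ conjugate to $T$. A function $\Phi$ on flags is \emph{$m$-uniform} if $\E_{T'}\|\Phi(\cdot,T')\|_{U^m(T')}^{2^m}$ is negligible. Since $xT'=Sx$ for $S=xT'x^{-1}$, we may also index flags by $(x,S)$. The left action of $S$ then gives the same notion of uniformity.

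\begin{proposition}\label{dir}
Assume $(H_s)$. Then there is a fixed $m$ such that, for every $1$-bounded $m$-uniform $\Phi$, the function $f=\E_{T'}\Phi(\cdot,T')$ has negligible $N_{s+1}(f)$.
\end{proposition}

\begin{proof}
With $S$ a random conjugate of $T$, define an operator $\cK$ by
$$\langle\cK v,w\rangle=\E_S\E_{h\in S^s}\E_{t\in S}\E_x(vb_h)(tx)\overline{(wb_h)(x)},\qquad b_h(x)=\prod_{\omega\ne0}\cC^{|\omega|}f(h^\omega x).$$
The right action gives the same operator. It is positive semidefinite and satisfies $|\cK v|\le\mathcal A|v|$. Also $\cK f\in\cF^{s+1}$ and $\langle\cK f,f\rangle=N_{s+1}(f)^{2^{s+1}}$.

\emph{Step 1: $\cK$ preserves uniformity.} Let $e$ be $1$-bounded, and suppose that $\|\cK e\|_{U^l(T')}$ is large, with $T'$ acting on the right. Then $\langle\cK u,e\rangle$ is large for some $u\in\cD^l(T')$. Hence $\E_{S,t}\|\bar e\,L_tu\|_{U^s(S)}$ is large, with $S$ acting on the left. The set $\cD^l(T')$ is closed under products and left translations, so
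$$\|\bar e\,L_tu\|_{U^s(S)}^{2^s}\le\E_{h\in S^s}\|\Delta_he\|_{U^l(T')}.$$
As the two actions commute, it follows that
$$\E_S\E_{h\in S^s}\|\Delta_he\|_{U^l(T')}^{2^l}=\E_{h'\in(T')^l}N_s(\Delta_{h'}e)^{2^s}$$
is large. By $(H_s)$, $\|e\|_{U^{l+n}(T')}$ is large. The same argument works with the sides exchanged.

Take $m=s+1+2n$. Apply $\cK$ to $\Phi$ with the right direction $T'$ held constant. Apply it again to the result with the left direction $S$ held constant. This produces an $(s+1)$-uniform function $\Phi_2$.

\emph{Step 2: $\cK$ has few large eigenvalues.} This is the local-to-global correlation argument of \cite{brs}. Let $\eps$ be large, and let $v_1,\dots,v_J$ be an orthonormal set of eigenvectors accounting for all the eigenvalues $\mu_j\ge\eps$. Put $v(x)=(v_j(x))_j\in\C^J$ and $\Psi=v\otimes\bar v/|v|$. Then $\eps J\le\E_{x,t}|\langle v(tx),v(x)\rangle|$. By Cauchy--Schwarz and \eqref{gap},
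$$\eps^2J\le\E_{x,t}\langle\Psi(tx),\Psi(x)\rangle\le|\E\Psi|^2+\eta J.$$
Also $|\E\Psi|^2\le\E_{x,y}|\langle v(x),v(y)\rangle|\le\sqrt J$. Hence $J$ is moderate. Since $|v_j|\le\eps^{-1}\mathcal A|v_j|$, each $v_j$ is within negligible $L^2$ distance of a moderate function.

\emph{Step 3: $\Phi_2$ is close to $\cK^2f$.} Put $c_l(T')=\langle\Phi(\cdot,T'),v_l\rangle$, so that $|c_l|\le1$. Up to $O(\eps)$ in $L^2$,
$$\Phi_2(x,S)=\sum_{j,l}\mu_j\mu_lv_j(x)\,\E_y\overline{v_j(y)}v_l(y)c_l(y^{-1}Sy).$$
Every non-trivial irreducible $\rho$ occurring in the functions on conjugates of $T$ has a $T$-fixed vector. So $\dim\rho\ge1/\eta$, and $\|\E_y\psi(y)\rho(y)\|_{\rm op}\le\eta^{1/2}\|\psi\|_2$ for every $\psi$. By Step 2, we may therefore replace each $c_l$ by its mean $\langle f,v_l\rangle$ at negligible cost. The sum then equals $\cK^2f$ up to $O(\eps)$.

This holds for every large $\eps$, so $\|\Phi_2-\cK^2f\|_2$ is negligible. Hence $N_{s+1}(\cK^2f)$ is negligible. Finally,
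$$\langle\cK f,f\rangle^3\le\langle\cK^2f,\cK f\rangle\le N_{s+1}(\cK^2f).\qedhere$$
\end{proof}

\section{The case of several factors, and alternating groups}

Both cases follow from one criterion.

\begin{proposition}\label{crit}
Let $\Gamma=H\rtimes C$, with $C=\langle g\rangle$ finite cyclic. Let $B\le H$ be abelian and normalised by $g$. Let $R$ be non-moderate and $\kappa$ large. Suppose that for every non-trivial irreducible character $\theta$ of $H$:
\begin{itemize}
\item[(i)] $\tau_\theta(g^u)$ is negligible for each moderate $u\ge1$;
\item[(ii)] for each fixed $n$, the group $B^*=\prod_{M\le R}(g^M-1)^nB$ contains an element $b$ with $|\theta(b)|\le(1-\kappa)\theta(1)$.
\end{itemize}
Define $N_s$ by a random conjugate of $C$. Then $N_s(f-P_Hf)$ is negligible for every fixed $s$ and every $1$-bounded $f$.
\end{proposition}

\begin{proof}
The projection onto $\rho^C$ is at most $|\E_{u\le J}\rho(g^u)|^2$ for every $J$. So (i) and \eqref{cliff} give \eqref{gap} for $T=C$, and with it $(H_1)$ and the case $s=1$. Assume $(H_s)$. Take $m$ from Proposition \ref{dir}, and then $n$ from Proposition \ref{meta} for the norm $N_m$.

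For $a\in H$, put $e_a=f-P_{aB^*a^{-1}}f$. Apply Proposition \ref{meta} on the cosets of $aBCa^{-1}$. It shows that $\|e_a\|_{U^m(T')}$ has negligible average over the $T'=(ab)C(ab)^{-1}$, $b\in B$. Choose $a$ and $b$ at random, and let $\Phi(\cdot,T')$ be the conditional expectation of $e_a$ given $T'$. Then $\Phi$ is $m$-uniform. By Proposition \ref{dir}, $N_{s+1}(f-\mathcal Mf)$ is negligible, where $\mathcal M=\E_aP_{aB^*a^{-1}}$. By telescoping, so is $N_{s+1}(f-\mathcal M^Jf)$ for moderate $J$.

On the $\theta$-isotypic component, $\mathcal M$ acts by the scalar $\dim\theta^{B^*}/\dim\theta$. By (ii) this is at most $1-\kappa/2$. With $J=\lceil\kappa^{-1}\log Q\rceil$, the norm $\|\mathcal M^Jf-P_Hf\|_2$ is negligible. This proves the conclusion for $s+1$. It also proves $(H_{s+1})$, since
$$N_{s+1}(P_Hf)=\|P_Hf\|_{U^{s+1}(T')}\le\|f\|_{U^{s+1}(T')}$$
for every $T'$, acting on either side.
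\end{proof}

We need one more fact on alternating groups. If $b\in A_m$ moves $m'>0$ points, then every element is a product of $O(m/m')$ conjugates of $b$ \cite{lieb}. For a non-trivial irreducible character $\theta$ of a perfect cover, $(1-|\theta(x)|^2/\theta(1)^2)^{1/2}$ is a subadditive class function. Indeed, it is a multiple of the Hilbert--Schmidt distance from $(\theta\otimes\bar\theta)(x)$ to the identity. It is at least $\sqrt3/2$ somewhere. Hence
\begin{equation}\label{length}
|\theta(b)|/\theta(1)\le1-c(m'/m)^2.
\end{equation}

\subsection{Case (B)}
Choose a fixed $c>0$ such that a given factor lies in a $g$-cycle of length less than $\ell=Q^c$ with negligible probability. This is possible by Proposition \ref{pair}(i): the least $\ell$ for which this probability exceeds $1/\ell$ cannot be moderate. Let $H_g$ be the product of the factors in cycles of length at least $\ell$. If $P_Kf=0$, then decomposing $f$ under $K$ shows that $\E_g\|P_{H_g}f\|_2^2$ is negligible.

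The group $H_g$ depends only on $gK$, so conjugating $g$ by a random element of $H_g$ preserves its law. Thus \eqref{goal} follows if Proposition \ref{crit} applies to $H_g\rtimes\langle g\rangle$, since we can pull $f$ back from each coset of $H_g\langle g\rangle$.

A non-trivial $\theta$ fixed by $g^u$ is non-trivial on at least $\ell/u$ moved factors. So (i) follows from \eqref{moved}.

For (ii), take one factor $L$ from each cycle, and let $\alpha$ be the automorphism of $L$ obtained by going round the cycle. We claim that there is $b\in L$, fixed by $\alpha$ modulo the centre, at which all non-trivial character ratios are at most $1-\kappa$, with $\kappa>0$ absolute. Every automorphism of a non-abelian simple group has a non-trivial fixed point \cite{rowley}. This suffices if $L$ has bounded order, and by \eqref{ratio} if $L$ is of Lie type.

Otherwise $L/Z(L)=A_m$ with $m$ big, and $\alpha\in S_m$. If $\alpha^2$ moves at least $m/3$ points, take $b=\alpha^2$. If not, multiply the $2$-cycles of $\alpha$ by transpositions pairing up its fixed points, omitting one transposition if necessary to make the product even. In both cases \eqref{length} proves the claim.

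Let $B$ be generated by $Z(H_g)$ and the conjugates of these elements $b$ under powers of $g$. Take $R=\ell^{1/3}$. The polynomial $\prod_{M\le R}(X^M-1)^n$ has degree less than $\ell$ and constant term $\pm1$. So for each factor, $B^*$ has an element whose component in that factor is a conjugate of $b^{\pm1}$ under $\langle g\rangle$. This gives (ii), and proves \eqref{goal} in case (B).

\subsection{Alternating groups}
We now start the proof of Theorem \ref{third}. By telescoping we may assume that some $f_{i_0}$ has mean zero, and we must show that $\E_g\lambda(g)$ is negligible. First let $G/Z(G)=A_m$, so that we may take $Q=m$.

A random element has no cycle of length at least $\eps m$ and divisible by $3$ with probability $O(\eps^c)$, for $\eps$ large. To see this, expose the cycles of a uniform element of $S_m$ one at a time. Each length is uniform among those available. Outside an event of probability $O(\eps^c)$, it takes $\gg\log(1/\eps)$ steps before fewer than $2\eps m$ points remain. Each such step produces the required cycle with conditional probability at least $1/10$. Passing to $A_m$ at most doubles the probability.

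Suppose that $\E_g\lambda(g)$ is large. By Proposition \ref{gen}(ii) and the preceding estimate, we can find a typical $g$ with two properties. The norm $\|f_{i_0}\|_{U^k(T')}$ has large average over the conjugates $T'$ of $\langle g\rangle$, and $g$ has a cycle of length $3w$ with $w/m$ large.

On that cycle, $g^w$ is a product of $w$ disjoint $3$-cycles, which $g$ permutes cyclically. Their lifts of order $3$ generate a subgroup $B\cong(\Z/3\Z)^w$ of $G$. With $R=w^{1/3}$, the group $B^*$ is non-zero and shift-invariant. So it contains an element with at least $2w/3$ non-zero coordinates. By \eqref{alt} and \eqref{length}, Proposition \ref{crit} applies with $H=G$. This is a contradiction.

\section{The case of bounded rank}

Let $G$ be of Lie type and bounded rank. We may assume that $G=\mathbf G^\sigma$ with $\mathbf G$ simply connected, and take $Q=q$. Suppose that $\E_g\lambda(g)$ is large. The aim is to move the shift $g$ into a Borel subgroup, where Corollary \ref{metacor} applies.

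There are boundedly many classes of maximal tori. All but a negligible proportion of $G$, and of each such torus, is regular semisimple. So for some maximal torus $T$, the average of $\lambda$ over a random element of a random conjugate of $T$ is large. Apart from negligible mass, the law of this element has bounded density on $G$. By \eqref{ratio}, $T$ satisfies \eqref{gap}.

\begin{lemma}\label{all}
Property $(H_s)$ holds for every fixed $s$.
\end{lemma}

\begin{proof}
Assume $(H_s)$, and take $m$ from Proposition \ref{dir}. Apply Lemma \ref{hahn} on the space of flags. For each $F\in\cF^{s+1}$ and large $\eps$, it gives a moderate $M$ and functions $u_S\in M\cD^m(S)$, for the left action, with $\E_S\|F-u_S\|_1\le\eps$.

Let $N_{s+1}(f)$ be large, and let $T'$ be any conjugate of $T$. Replacing inputs by their dual functions, we find $F_\omega\in\cF^{s+1}$ such that
$$\E_S\E_{h\in S^{s+1}}\E_xf(x)\prod_{\omega\ne0}F_\omega(h^\omega x)$$
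is large. Apart from negligible mass, $h^\omega T'h^{-\omega}$ has bounded density among the conjugates of $T$. So we can replace the $F_\omega$, one at a time, by their approximations in these directions. At each step we choose $\eps$ small in terms of the earlier values of $M$. The resulting product, as a function of $x$, lies in a moderate multiple of $\cD^m(T')$. Hence $\|f\|_{U^m(T')}$ is large for the left action. The right action is symmetric.
\end{proof}

The next lemma nests dual functions, as in the concatenation argument of Tao and Ziegler \cite{tz}. We write $T^i$ additively.

\begin{lemma}\label{curve}
For each fixed $i$ there are a finite abelian group $P$ and boundedly many surjective homomorphisms $\phi_j\colon P\to T^i$ with the following property. For $F\in\cF^k$, $y\in G$ and large $\eps$, there are a moderate $M$ and $1$-bounded functions $b_{j,\alpha}$, $\alpha\in[0,1]$, such that for every $\mathbf t\in T^i$,
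$$\E_x\Big|F(xt_1y\cdots t_iy)-M\,\E_\alpha\E_{p\in P}\prod_jb_{j,\alpha}(x,\mathbf t+\phi_j(p))\Big|\le\eps.$$
\end{lemma}

\begin{proof}
Suppose that a $1$-bounded $e$ correlates with a member of $\cF^k$. Write the correlation as an average over cubes for the left action, and treat the vertices $\omega\ne0$ in turn. The dual function at that vertex lies in $\cF^k$, and by Lemma \ref{all} it has large $U^n(T)$ norm for the right action. So the input can be replaced by a member of $\cD^n(T)$ built from functions in $\cF^k$. At the end, $e$ correlates with a function
\begin{equation}\label{self}
x\mapsto\E_{p\in P_0}\prod_jF_j(x\psi_j(p)),\qquad F_j\in\cF^k.
\end{equation}
Here $P_0=T^{n(2^k-1)}$, and the $\psi_j\colon P_0\to T$ are boundedly many surjective homomorphisms, independent of $e$. By Lemma \ref{hahn}, every member of $\cF^k$ can be approximated in $L^1$ by a moderate multiple of an average of functions \eqref{self}.

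Now induct on $i$, the case $i=0$ being trivial. Put $z=xt_1y\cdots t_{i-1}y$, which is uniform for each $\mathbf t$. Approximate $F(\cdot\,y)$ as above, and evaluate at $zt_i$. This gives factors $F_j(zu)$ with $u=t_i\psi_j(p)$. For each $u$, the function $F_j(\cdot\,u)$ lies in $\cF^k$. Apply the induction hypothesis to these functions, with independent auxiliary variables and successively smaller errors for different $j$. Each resulting factor depends on $\mathbf t$ only through a translate of $\mathbf t$ by a surjective homomorphism of the auxiliary variables.
\end{proof}

By Proposition \ref{gen}(i), we may replace the $f_i$ one at a time by members of $\cF^k$, keeping the average of $\lambda$ over conjugates of $T$ large. We can keep $f_{i_0}$ of mean zero by first subtracting the mean from its dual function, since $F-\E F\in2\cF^k$ for $F\in\cF^k$. After these replacements $\E_g\lambda(g)$ is still large.

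Apply Lemma \ref{curve} to the $2k$ factors of $\lambda(ty)$, with all the $t_l$ equal to $t$. Each function $b_{j,\alpha}$ that appears is invariant under a subgroup of the pairs $(t,p)$ that projects onto $T$. By \eqref{box} we conclude:
\begin{equation}\label{orth}
\E_yw(y)\lambda(y)\text{ is negligible}
\end{equation}
whenever $w$ is bounded and has negligible $U^J(T)$ norm, for the left action, for every fixed $J$.

For regular semisimple $y$, let $\nu(y)$ be the number of $\sigma$-stable Borel subgroups containing $y$. Let $\nu(y)=0$ for other $y$.

\begin{lemma}
The function $w=\nu-1$ satisfies the hypothesis of \eqref{orth}.
\end{lemma}

\begin{proof}
It is bounded by the order of the Weyl group $W$. It suffices to show that $\E_y\prod_j\nu(t_jy)=1+O(q^{-1/2})$ for boundedly many $t_j\in G$ that are distinct modulo the centre.

The sum over $y$ counts the $\sigma$-fixed points of the variety $X$ of tuples $(y,\mathbf B_1,\mathbf B_2,\dots)$, where $t_jy$ is regular semisimple and lies in the Borel subgroup $\mathbf B_j$. This is a fibre product of irreducible Galois covers of an open subset of $\mathbf G$, each with group $W$. The $j$th cover is unramified outside $t_j^{-1}\Sigma$, where $\Sigma$ is the divisor of elements that are not regular semisimple. Its inertia groups along this divisor contain the reflections, and so generate $W$. This is seen by pulling back $\mathbf T\to\mathbf T/W$, where $\mathbf T$ is a maximal torus, under the Steinberg map.

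The divisors $t_j^{-1}\Sigma$ have no common components. Indeed, the components of $\Sigma$ are conjugation-invariant. If $t\Sigma_1=\Sigma_2$ with $t$ non-central, then the left stabiliser of $\Sigma_1$ is an infinite closed normal subgroup, and so is all of $\mathbf G$, which is impossible.

Thus a common subcover of one cover and the compositum of the others has trivial inertia, and is trivial. So $X$ is irreducible, and the Lang--Weil estimate gives the claim. For Suzuki and Ree groups the estimate follows from the trace formula for $\sigma$ \cite[\S11]{dl} and Deligne's bounds, as the Betti numbers of $X$ are bounded \cite{katz}.
\end{proof}

Hence $\E_y\nu(y)\lambda(y)$ is large. So $\E_H\E_{y\in H}\lambda(y)$ is large, where $H$ is a random Borel subgroup of $G$. Let $B\lhd H$ be the highest root subgroup; for Suzuki and Ree groups, take the centre of the unipotent radical. It is the additive group of a field with at least $q$ elements, on which $H$ acts through a multiplicative subgroup of bounded index. So for moderate $M$ we have $(y^M-1)^nB=B$ for all but a negligible proportion of $y\in H$.

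Proposition \ref{gen}(ii) and Corollary \ref{metacor} now show that $\E_H\|P_Bf_{i_0}\|_2^2$ is large. But this is at most $\max_{\theta\ne1}\dim\theta^B/\dim\theta$, which is negligible by \eqref{ratio}. This proves Theorem \ref{third} in bounded rank.

\section{The case of large rank}

It remains to treat classical groups whose natural module has dimension $N\to\infty$. We may take $Q=q^N$. Here we use commuting quasirandom subgroups instead of cyclic groups.

\begin{lemma}\label{local}
Let $W=2k^3+2k$. Let $L$ be a finite group with no non-trivial irreducible representation of moderate dimension. Let $a_j,b_j$ be independent and uniform in $L$ for $|j|\le W$, and equal to $1$ otherwise. Put $x_i=(a_jb_{j-i})_{j\in\Z}$. If the $f_i$ are $1$-bounded and $\E\prod_{i=0}^{k-1}f_i(x_i)$ is large, then the average of each $f_i$ over its coordinate $0$ has large $L^2$ norm.
\end{lemma}

\begin{proof}
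Expanding in irreducible representations gives, for $1$-bounded $\phi$ and a negligible $\eta$,
\begin{align}
\E_{a,b,a',b'}|\E_h\phi(ahb,a'h^{-1}b')|^2&\le|\E\phi|^2+\eta,\label{one}\\
\E_{a,a'}|\E_b\phi(ab)\overline{\phi(a'b)}|^2&\le|\E\phi|^2+\eta.\label{four}
\end{align}
Let $(C_d)$ be the following assertion: whenever the average is large, each $f_i$ has large box norm in the coordinates $J$, for every $d$-element set $J\subset[-dk,dk]$. We need $(C_1)$.

First let $d=2k^2$. Then $J$ contains $k-1$ indices at mutual distance at least $2k$. Assign one such index $j$ to each $i'\ne i$. The substitution $a_j\mapsto a_jh_{i'}$, $b_{j-i'}\mapsto h_{i'}^{-1}b_{j-i'}$ leaves $x_{i'}$ unchanged. It acts on the coordinates $j$ and $j+i-i'$ of $x_i$ as in \eqref{one}, and these pairs of coordinates are disjoint for different $i'$. The box inequality in the variables $h_{i'}$ removes every function except $f_i$. By \eqref{one}, each direction of the resulting box norm can in turn be replaced by free variation of its two coordinates. Monotonicity gives $(C_d)$.

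Now assume $(C_{d+1})$, with $d\ge1$, and take $i$ and a $d$-element set $J$. For $i'\ne i$, the set $J\cup(J+i'-i)$ has at least $d+1$ elements. Apply $(C_{d+1})$ to the dual functions in turn. Each $f_{i'}$ is then replaced by a product of $1$-bounded functions, each omitting a coordinate from this set. So each factor omits one of the $2d$ variables $a_j,b_{j-i}$, $j\in J$. Hence $f_i(x_i)$ has large box norm in these variables. Applying \eqref{four} to each pair $a_j,b_{j-i}$ in turn gives $(C_d)$.
\end{proof}

\begin{lemma}\label{blocks}
There is a fixed $\eps>0$ such that the following holds for all but a negligible proportion of $g\in G$. There is a perfect subgroup $L\le G$, acting as $\SL_m$ on a block of the natural module and trivially on a complement, with $m=\lfloor\eps N\rfloor$, such that the groups $g^jLg^{-j}$, $|j|\le W+k$, commute.
\end{lemma}

\begin{proof}
Perfect subgroups that commute modulo the centre commute. So we may work in the matrix group, over its field $\mathbf F$. Put $W'=4(W+k)$.

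For $v\ne0$, expose $gv,g^2v,\dots,g^{2W'}v$ in turn. By Witt's theorem, as long as the vectors so far are independent, the next is uniform among at least $|\mathbf F|^{N-O(1)}$ values. So the expected number of $v$ giving a dependence is $|\mathbf F|^{O(1)}$. By Markov's inequality, we may assume that $\dim\ker p(g)\le N/2$ for every non-zero polynomial $p$ of degree at most $2W'$.

Choose $v_1,\dots,v_m$ greedily so that the $g^jv_l$, $|j|\le W'$, are independent and, if there is a form, span a totally singular subspace. At each step, Warning's theorem gives at least $|\mathbf F|^{N-O(m)}$ vectors satisfying the linear and quadratic conditions. At most $|\mathbf F|^{N/2+O(m)}$ vectors create a dependence. So the choice is possible if $\eps$ is small.

Choose $w_l$ with $(g^jv_{l'},w_l)=\delta_{j0}\delta_{ll'}$ for $|j|\le W'$. In the linear case the $w_l$ are covectors, and $L$ is $\SL(\langle v_1,\dots,v_m\rangle)$, acting trivially on their common kernel.

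In the other cases, adding $cg^{-j}v_{l'}$ to $w_l$ adds $c$ to $(g^jw_l,w_{l'})$, for $0<j\le W'/2$. It changes none of the other pairings in this range. So we can make all these pairings vanish. Adding combinations of the $v_{l'}$ then makes the $w_l$ span a totally singular subspace. Now $E=\langle v_l,w_l:l\le m\rangle$ is hyperbolic, and orthogonal to $g^jE$ for $0<|j|\le W'/2$. Let $L$ be $\SL_m(\mathbf F)$, acting naturally on the $v_l$, dually on the $w_l$, and trivially on $E^\perp$.
\end{proof}

Take such $g$ and $L$. The average of $\E_x\prod_if_i(xg^i)$ over the conjugacy class of $g$ equals $\E_{x,y}\prod_if_i(xg^iy)$. Replace $x$ by $x\prod_jg^ja_jg^{-j}$, and $y$ by $(\prod_jg^jb_jg^{-j})y$. If the average is large, then Lemma \ref{local} shows that
$$\E_{x,y}|\E_{l\in L}f_{i_0}(xly)|^2$$
is large. Since $f_{i_0}$ has mean zero, this quantity is at most $\max_{\theta\ne1}\dim\theta^L/\dim\theta$. All but a negligible proportion of the elements of $L$ have support at least $m/2$, so it is negligible by \eqref{ratio}.

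Thus, for arbitrary $1$-bounded functions, $|\E_{x,g}\prod_if_i(xg^i)|$ is at most $|\E f_{i_0}|$ plus a negligible quantity. Apply this to the functions $f_i\overline{L_cf_i}$ and average over $c\in G$, as in \cite{tao}. We find that $\E_g\lambda(g)$ is at most $\E_c|\langle f_{i_0},L_cf_{i_0}\rangle|$ plus a negligible quantity. When $f_{i_0}$ has mean zero, this is negligible by quasirandomness. This completes the proof of Theorem \ref{third}, and hence of Theorems \ref{fourth}, \ref{second} and \ref{first}.

\end{document}
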